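\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{setup}[defn]{Hypothesis}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\gen}{\mathrm{gen}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Lie}{Lie}
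\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gr}{gr}
\newcommand{\be}{\begin{enumerate}[(a)]}
\newcommand{\ee}{\end{enumerate}}

\begin{document}

\title[Rigidity and irreducibility on open subgroups]{Rigidity and irreducibility of $p$-adic representations on open subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an absolutely irreducible admissible unitary Banach representation of a $p$-adic reductive group with an infinitesimal character is either parabolically induced or rigid: every operator commuting with an open subgroup commutes with a fixed subgroup of finite index. We determine when two such representations agree on an open subgroup, and we give a converse to the irreducibility theorems for geometrically induced locally analytic representations.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

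Let $G$ be the group of rational points of a connected reductive group over $\Qp$, with Lie algebra $\fg$. By restriction of scalars, this includes reductive groups over any finite extension $F$ of $\Qp$. We consider admissible Banach and locally analytic representations of $G$ over a finite extension $E$ of $\Qp$. Irreducibility is always topological, and homomorphisms are continuous.

A main source of irreducible representations is parabolic induction and its geometric variants. Ardakov and Schmidt \cite{AS} show that geometric induction of equivariant $\mathcal D$-modules from the stabilisers of certain Schubert varieties produces simple objects. In this way they recover cases of the irreducibility theorem of Orlik and Strauch \cite{OS}. Their argument gives irreducibility already for a compact open subgroup. On smaller subgroups an induced representation splits along the orbits on the flag variety, and its algebra of intertwining operators grows without bound.

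This paper is about the converse. How does an \emph{arbitrary} irreducible representation behave on small open subgroups, and is induction the only source of such growth? For smooth representations it is not, as supercuspidal representations show. For unitary Banach representations with an infinitesimal character we prove that it is, for every $G$ and every $p$.

\subsection{The main rigidity result}
Call a representation $\Pi$ \emph{rigid} if there is an open normal subgroup $G_1$ of finite index in $G$ such that
\[\End_U(\Pi)=\End_{G_1}(\Pi)\quad\text{for every open subgroup } U\subseteq G_1.\]
Every open normal subgroup contains the subgroup $G^+$ generated by the unipotent radicals of the parabolic subgroups. So if $G=G^+$, for instance if $G=\SL_n(F)$, then $G_1=G$.

Call an admissible unitary Banach representation \emph{induced} if, after enlarging $E$, it is isomorphic to a continuous induction $\Ind_Q^G\sigma$, where $Q=LN$ is a proper parabolic subgroup and $\sigma$ is an admissible unitary representation of $L$. Finally, $\Pi$ is \emph{$Z(\fg)$-finite} if its space $\Pi^{\an}$ of locally analytic vectors is killed by an ideal of finite codimension in the centre $Z(\fg)$ of $U(\fg)_E$. This holds if $\Pi^{\an}$ has an infinitesimal character, as is the case for many Hecke eigenspaces in completed cohomology \cite{DPS2}.

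\begin{MainThm}\label{A}
Let $\Pi$ be an absolutely irreducible admissible unitary Banach representation of $G$ which is $Z(\fg)$-finite. Then $\Pi$ is either induced or rigid, and not both.
\end{MainThm}

The proof is completed in \S\ref{sec-imprim}.

\subsection{Restriction and induction}
Fix a minimal parabolic subgroup. Theorem \ref{A} tells us exactly what the restriction to a small open subgroup remembers.

\begin{MainThm}\label{B}
Let $\Pi$ be as in Theorem \ref{A}. After enlarging $E$, we have $\Pi\cong\Ind_Q^G\sigma$ for a unique standard parabolic subgroup $Q=LN$ and a unique rigid admissible unitary representation $\sigma$ of $L$.
\be
\item For every compact open subgroup $U$, the algebra $\End_U(\Pi)$ is finite dimensional, and
\[\End_U(\Pi)\cong\prod_{g\in U\backslash G/Q}\End_{g^{-1}Ug\cap Q}(\sigma).\]
\item Let $(Q',\sigma')$ be attached in the same way to $\Pi'$. Then $\Pi$ and $\Pi'$ are isomorphic on some open subgroup of $G$ if and only if $Q=Q'$ and $\sigma$, $\sigma'$ are isomorphic on an open normal subgroup of $L$.
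\ee
\end{MainThm}

This is proved in \S\ref{sec-resind}. For $G=\GL_n(F)$ it follows that a non-induced $\Pi$ is determined by its restriction to any open subgroup $U$, up to twist by a character trivial on $U$ (Corollary \ref{GLn}). In particular $\Pi|_{\GL_n(\cO_F)}$ determines $\Pi$ up to an unramified twist, as an inertial $p$-adic Langlands correspondence would require.

\subsection{Irreducibility on open subgroups}
Let $d$ be the canonical (Gelfand--Kirillov) dimension of $\Pi$. The \emph{generic length} of $\Pi|_U$ is the largest number of subquotients of dimension $d$ in a finite chain of closed $U$-stable subspaces.

\begin{MainThm}\label{C}
Let $\Pi$ be an absolutely irreducible admissible $Z(\fg)$-finite Banach representation of $G$.
\be
\item There are a parabolic subgroup $P$ and an integer $c\geq1$ such that $\Pi|_U$ has generic length $c\cdot|U\backslash G/P|$ for all sufficiently small open subgroups $U$.
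\item Suppose that $\Pi$ is unitary, is not induced, and has finite length for one compact open subgroup. Then every closed subspace stable under an open subgroup is stable under $G_1$. In particular, if $G=G^+$, then $\Pi$ is irreducible for every open subgroup.
\ee
\end{MainThm}

The two parts are proved in Corollary \ref{length} and \S\ref{sec-imprim}. If $G$ is the unit group of a division algebra, then (a) says that the generic length is bounded independently of $U$. The finite length hypothesis in (b) cannot be dropped, because of locally algebraic vectors.

\subsection{Application to locally analytic representations}
Call an admissible locally analytic representation $V$ \emph{tame} if, for some compact open subgroup, it is a subquotient of the locally analytic vectors of an admissible Banach representation of the same dimension as $V$. The top-dimensional subquotients of any $\Pi^{\an}$ are tame.

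\begin{MainThm}\label{D}
Let $G$ be semisimple and let $V$ be a tame absolutely irreducible admissible locally analytic representation of $G$. Suppose that $V$ is not geometrically induced from a proper parabolic subgroup, in the sense of Definition \ref{geomind}.
\be
\item $V$ is rigid, and every continuous $\fg$-linear endomorphism of $V$ commutes with $G_1$.
\item If $G=G^+$ and $V$ has finite length for one compact open subgroup, then $V$ is topologically irreducible as a $\fg$-module.
\ee
\end{MainThm}

The proof is in \S\ref{sec-la}. Part (b) is an analogue of Harish-Chandra's theorem that irreducibility of admissible representations of connected real semisimple groups is detected by the Lie algebra. We do not treat the constituents of $\Pi^{\an}$ of smaller dimension, nor Banach representations which are not $Z(\fg)$-finite.

\subsection{Earlier work and method}
The closest earlier result is due to Dotto \cite{Do}. For $\GL_2(\Qp)$ with $p\geq5$, and under a genericity condition, he proves Corollary \ref{GLn} for suitable parahoric subgroups and studies irreducibility under $\GL_2(\Zp)$. His proof uses the explicit mod $p$ representation theory of that group. Finiteness theorems for $\GL_2$ and its inner forms are proved in \cite{DPS1,Di}, and Bode \cite{Bo} studies induction \emph{from} open subgroups. We know of no earlier form of Theorems \ref{A}--\ref{D} for general $G$.

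We first work modulo representations of smaller dimension. We restrict to ever deeper congruence subgroups and record the characters by which a constituent can be twisted without changing it. These characters converge to a subspace $W\subseteq\fg^*$, which we call a \emph{vertex}, borrowing Green's term. At one particular radius of convergence, twisting by a character of order $p$ translates the characteristic variety. This forces $W$ to be nilpotent, and then to be the annihilator of a parabolic subalgebra. The generic intertwining operators therefore form a sheaf of algebras on a flag variety. We return to actual operators using Bernstein's stabilisation theorem.

The labelling of characters by $\fg^*$ is that of Howe's Kirillov theory, and the group of self-twists resembles the Connes spectrum. Characteristic varieties and symbols of central elements are used as in \cite{AW,DPS1,So}. Detecting induction by an action of functions on the coset space is Mackey's idea; for Iwasawa algebras it appears in \cite{Ar12}.

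\section{Some complements on Iwasawa modules and coadmissible modules}

\subsection{Modules and dimension}
For a compact open subgroup $U$, let $\Lambda(U)=\cO_E[[U]][1/p]$ and let $D(U)$ be the locally analytic distribution algebra. We treat two cases together.
\begin{itemize}
\item In the \emph{Banach case}, a $U$-module $S$ is a finitely generated $\Lambda(U)$-module, and $S^{\an}=D(U)\otimes_{\Lambda(U)}S$.
\item In the \emph{analytic case}, a $U$-module $S$ is a coadmissible $D(U)$-module, and $S^{\an}=S$.
\end{itemize}
These are the duals of the admissible representations of $U$ \cite{ST02,ST03}. A $G$-module is the dual of an admissible representation of $G$. Submodules are always closed.

We enlarge $E$ whenever convenient. Formally, we work in the direct limit of these categories over all finite $E$. It is an abelian category, linear over $C=\overline{\mathbb Q}_p$, whose simple objects are the absolutely simple modules.

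Put $m=\dim G$. The dimension $d(S)$ is $m$ minus the grade of $S$. We use its standard properties \cite[\S8]{ST03}, \cite[\S3]{DPS1}. It is unchanged by restriction to open subgroups, twisting, extension of scalars and the exact functor $S\mapsto S^{\an}$. The dimension of an extension is the maximum of the dimensions of its two ends. Every module has a largest submodule of dimension less than a given integer.

\begin{setup}\label{hyp}
Until the end of \S\ref{sec-rigid}, $M$ is a simple $G$-module of dimension $d$ such that
\be
\item $M^{\an}$ is killed by an ideal of finite codimension in $Z(\fg)$;
\item for some compact open $U$, $M^{\an}$ is a subquotient of $D(U)\otimes_{\Lambda(U)}M_1$ for a finitely generated $\Lambda(U)$-module $M_1$ of dimension $d$.
\ee
\end{setup}

Condition (b) passes to smaller $U$, and is automatic in the Banach case. We call a module \emph{negligible} if its dimension is less than $d$. The largest negligible submodule of $M$ does not depend on $U$. It is therefore $G$-stable, hence zero.

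\subsection{Characteristic varieties}\label{sec-char}
A lattice $\cL\subset\fg$ is \emph{good} if $[\cL,\cL]\subseteq p^2\cL$ and $K=\exp\cL$ is a uniform open subgroup for which \ref{hyp}(b) holds. Every lattice has a good multiple. Fix a good lattice with basis $x_1,\dots,x_m$, and put
\[K_n=\exp(p^n\cL),\qquad b_i=\exp(x_i)-1.\]
Let $\zeta$ be a primitive $p$-th root of unity and $\rho_0=|\zeta-1|$. For $\rho\in p^{\mathbb Q}\cap[\rho_0,1)$, let $D_\rho(K)$ be the completion of $D(K)$ for the norm $\|\sum c_\alpha b^\alpha\|=\sup|c_\alpha|\rho^{|\alpha|}$. This norm does not depend on the basis. Let $\F$ be the residue field of $E$. If $t\in E$ has $|t|=\rho$, then the reduction of the unit ball of $D_\rho(K)$ is the polynomial ring $\F[X_1,\dots,X_m]$, where $X_i$ is the class of $b_i/t$ \cite[\S4]{ST03}.

The functor $S\mapsto S_\rho=D_\rho(K)\otimes_{D(K)}S^{\an}$ is exact. Let $\Ch(S_\rho)\subseteq\mathbb A^m_{\overline\F}$ be the support of the reduction of a finitely generated lattice in $S_\rho$. We recall the following from \cite[\S3]{AW} and \cite[\S8]{ST03}. The variety does not depend on the lattice, and that of an extension is the union of those of its ends. We have $\dim\Ch(S_\rho)\leq d(S)$, with equality for $\rho$ close to $1$. On modules of dimension at most $d$, the multiplicities of the $d$-dimensional components are well defined and additive.

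A \emph{cone} is a closed subvariety stable under scaling.

\begin{lem}\label{cone}
There are a cone $\mathcal Z$ of dimension at most $d$ and an integer $\mu$ such that, for all $\rho$ close to $1$, $\Ch(M_\rho)\subseteq\mathcal Z$ and the multiplicities of its $d$-dimensional components add up to at most $\mu$.
\end{lem}
\begin{proof}
By \ref{hyp}(b) and additivity, it is enough to prove this for a module $\Lambda(K)/J$ of dimension at most $d$. Let $\varpi$ be a uniformiser of a field of definition $E$. Put $J^\circ=J\cap\cO_E[[K]]$, and let $\bar J$ be its image in $\F[[K]]$. The ideal $\gr\bar J\subseteq\F[X]$ of leading forms defines a cone of dimension $d(\Lambda(K)/J)$ \cite[\S3]{DPS1}.

Choose finitely many $\lambda\in J^\circ$ whose reductions have leading forms generating $\gr\bar J$. If the leading form $\phi$ of $\bar\lambda$ has degree $a$, then the coefficients of $\lambda$ in degrees less than $a$ are divisible by $\varpi$. So $t^{-a}\lambda$ reduces to $\phi(X)$ as soon as $\rho^a>|\varpi|$. For $\rho$ close to $1$, the reduction of the lattice generated by $1$ is thus a quotient of a scalar extension of $\F[X]/\gr\bar J$.
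\end{proof}

For a $K_n$-module $S$ of dimension at most $d$, form the characteristic variety of $D_{\rho_0}(K_n)\otimes S^{\an}$ using the basis $p^nx_i$ and $t=\zeta-1$. Let $Z_n(S)$ be the union of its $d$-dimensional components.

\begin{lem}\label{Zn}
Let $S$ be a non-negligible $K$-subquotient of $M$. For all large $n$, the variety $Z_n(S)$ is non-empty, and every component of $Z_n(M)$ is a cone.
\end{lem}
\begin{proof}
Choose $t$ with $t^{p^n}=\zeta-1$ and put $\rho=|t|$. By the binomial theorem, $((1+b_i)^{p^n}-1)/(\zeta-1)$ lies in the unit ball of $D_\rho(K)$ and reduces to $X_i^{p^n}$. Hence $D_\rho(K)$ is free over $D_{\rho_0}(K_n)$ on the $b^\alpha$ with all $\alpha_i<p^n$. These also form a basis of $D(K)$ over $D(K_n)$, so
\[S_\rho=D_{\rho_0}(K_n)\otimes_{D(K_n)}S^{\an}.\]
Thus $Z_n(S)$ is the image of the $d$-dimensional part of $\Ch(S_\rho)$ under $(X_i)\mapsto(X_i^{p^n})$, and likewise for $M$. As $n\to\infty$ we have $\rho\to1$. So for large $n$ this part is non-empty, and its components are components of $\mathcal Z$, hence cones.
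\end{proof}

\subsection{Generic endomorphisms}
Let $\cQ(U)$ be the Serre quotient of the category of $U$-modules of dimension at most $d$ by the negligible ones. Its morphisms are
\[\Hom^{\gen}_U(S,S')=\varinjlim\Hom_U(S_1,S'/S'_0),\]
where $S'_0$ is the largest negligible submodule of $S'$, and $S_1$ runs over the submodules of $S$ with negligible quotient. The subobjects of $M$ in $\cQ(U)$ correspond to its \emph{saturated} submodules, that is, those whose quotient has no non-zero negligible submodule. The variety $Z_n(S)$ depends only on the isomorphism class of $S$ in $\cQ(K_n)$.

\begin{lem}\label{clifford}
Let $U$ be compact open, and let $U'$ be open and normal in $U$.
\be
\item $\Hom^{\gen}_U(S,S')=\Hom^{\gen}_{U'}(S,S')^{U/U'}$. If $U/U'$ is abelian, then
\[\Hom^{\gen}_{U'}(S,S')=\bigoplus_{\eta:\,U/U'\to C^\times}\Hom^{\gen}_U(S,S'\otimes\eta).\]
\item $M$ is semisimple of finite length in $\cQ(U)$. We call its simple summands \emph{$U$-constituents}.
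\item The $U'$-constituents of a $U$-constituent $S$ are conjugate under $U$, up to isomorphism.
\item Let $U/U'$ be abelian, let $S'$ be a $U'$-constituent of a $U$-constituent $S$, and let $\chi$ be a smooth character of $U$ with $S'\otimes\chi\cong S'$. Then $S\otimes\chi\eta\cong S$ for some character $\eta$ of $U/U'$.
\ee
\end{lem}
\begin{proof}
A $U'$-submodule with negligible quotient contains a $U$-stable one, namely the intersection of its conjugates. This gives the first formula of (a). The second is the decomposition into eigenspaces.

Take a good lattice with $K\subseteq U$. Given a finite chain of submodules of $M$ with non-negligible steps, choose $\rho$ so close to $1$ that each step has a $d$-dimensional characteristic variety. By Lemma \ref{cone} there are at most $\mu$ steps. So $M$ has finite length in $\cQ(U)$.

A simple subobject $S$ of $M$ in $\cQ(U)$ is the sum of the $U$-conjugates of any simple subobject of $S$ in $\cQ(U')$. This gives (c). Conversely, by averaging projections, an object that is semisimple over $U'$ is semisimple over $U$. So the saturated submodule corresponding to the socle of $M$ is independent of $U$. It is therefore $G$-stable, and equal to $M$. This proves (b).

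In (d) we have $\Hom^{\gen}_{U'}(S,S\otimes\chi)\neq0$, and (a) applies.
\end{proof}

\begin{defn}
Put $A=\varinjlim_U\End^{\gen}_U(M)$ and $B=\varinjlim_U\End_U(M)$.
\end{defn}

These are $C$-algebras on which $G$ acts smoothly by conjugation. We have $B\subseteq A$, since $M$ has no non-zero negligible submodule. By Lemma \ref{clifford}, $A^U=\End^{\gen}_U(M)$ is a semisimple Artinian ring.

\begin{lem}\label{ideal}
Let $J$ be a non-zero $G$-stable ideal of $B$. If a $U$-submodule $M'\subseteq M$ contains $bM$ for all $b\in J$, then $M'=M$. In particular, $J$ is not nilpotent.
\end{lem}
\begin{proof}
The closed $G$-stable subspace $\bigcap_g gM'$ contains every $bM$, so it is $M$. If $J^s=0\neq J^{s-1}$, then the kernel of a non-zero element of $J^{s-1}$ contradicts this.
\end{proof}

\section{The vertex}

\subsection{Self-twists}
Fix an injective character $\psi:\Qp/\Zp\to C^\times$ with $\psi(1/p)=\zeta$. Let $\cL^*\subset\fg^*$ be the dual lattice. For $1\leq k\leq n$, the Campbell--Hausdorff formula shows that the characters of $K_n/K_{n+k}$ are
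\[\chi_{n,k,w}(\exp(p^nx))=\psi(p^{-k}w(x)),\qquad w\in\cL^*/p^k\cL^*.\]
For $k<n$ they satisfy
\begin{equation}\label{chars}
\chi_{n,k+1,w}^p=\chi_{n,k+1,pw}=\chi_{n,k,w},\qquad\chi_{n,k+1,w}|_{K_{n+1}}=\chi_{n+1,k,w}.
\end{equation}
For a $K_n$-constituent $S$, define the group
\[W_k(S)=\{w\in\cL^*/p^k\cL^*:\ S\otimes\chi_{n,k,w}\cong S\text{ in }\cQ(K_n)\}.\]
A \emph{chain} is a sequence $(S_n)_{n\geq0}$ in which $S_n$ is a $K_n$-constituent of $M$ and $S_{n+1}$ is isomorphic to a constituent of $S_n$. Every $K_n$-constituent occurs in a chain.

Let $\Gr$ be the compact space of all subspaces of $\fg^*$. For $W\in\Gr$, let $W[k]$ be the image of $W\cap\cL^*$ in $\cL^*/p^k\cL^*$.

\begin{prop}\label{vertex}
There is an integer $n_0$ such that, for every chain, there is a unique $W\in\Gr$ with
\[W_k(S_n)=W[k]\qquad\text{whenever } n\geq n_0\text{ and }k<n.\]
The set $Y$ of subspaces arising in this way is a finite union of $K$-orbits.
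\end{prop}
\begin{proof}
Lemma \ref{clifford}(d) and \eqref{chars} give, for $k<n$,
\[W_k(S_{n+1})\ \subseteq\ \big(W_{k+1}(S_n)\bmod p^k\big)\ \subseteq\ W_k(S_n).\]
So the finite groups $W_k(S_n)$ decrease with $n$ to a limit $W_k^\infty$, and $W_{k+1}^\infty$ maps onto $W_k^\infty$. Put $W^\circ=\varprojlim W_k^\infty\subseteq\cL^*$. By \eqref{chars}, if $w\in\cL^*$ and $pw\in W^\circ$, then $w\in W^\circ$. Hence $W=\Qp W^\circ$ satisfies $W[k]=W_k^\infty$ for all $k$, and this determines $W$.

By Lemma \ref{clifford}(c), the order of $W_1(S_n)$ depends only on $n$ and on the class of $S_0$. There are finitely many such classes. So there is an $n_0$ with $W_1(S_n)=W[1]$ for all chains and all $n\geq n_0$. For such $n$ and $k<n$, the group $W_k(S_n)$ is killed by $p^k$, and its $p$-torsion is isomorphic to $W_1(S_n)$. Its order is therefore at most $p^{k\dim W}$. Since it contains $W[k]$, it equals $W[k]$.

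Let $W,W'$ come from two chains with the same $S_0$. By Lemma \ref{clifford}(c), for each $k$ there is $g\in K$ with $W'[k]=(gW)[k]$. By compactness $W'\in KW$.
\end{proof}

We call $W$ a \emph{vertex} of each term of the chain. Replacing $\cL$ by $p\cL$ only shifts the indices, and does not change the vertices.

\begin{cor}\label{split}
Let $S$ be a $K_n$-constituent with $n>\max(n_0,1)$, having a vertex of dimension $r$. Then $S$ has length at most $p^r$ in $\cQ(K_{n+1})$.
\end{cor}
\begin{proof}
By Lemma \ref{clifford}(a), $\End^{\gen}_{K_{n+1}}(S)$ has dimension $|W_1(S)|=p^r$ over the division ring $\End^{\gen}_{K_n}(S)$. So it contains at most $p^r$ non-zero orthogonal idempotents.
\end{proof}

\subsection{Central idempotents}
We write $C^\infty(-)$ for locally constant $C$-valued functions. Given $f\in C^\infty(\Gr)$, choose $k$ such that $f(W)$ depends only on $W[k]$, and let $n>\max(k,n_0)$. Let $\theta(f)\in A^{K_n}$ act on each $K_n$-constituent by the value of $f$ at any of its vertices. This is well defined by Proposition \ref{vertex}, and independent of $n$. As $\theta(f)$ is central in $A^{K_n}$ for all large $n$, it is central in $A$.

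\begin{prop}\label{theta}
The map $\theta$ does not depend on $\cL$. It induces a $G$-equivariant embedding of $C^\infty(Y)$ in the centre of $A$, and $Y$ is a single $G$-orbit.
\end{prop}
\begin{proof}
Let $\cL'$ be another good lattice, with groups $K'_n$. After scaling, $p^a\cL\subseteq\cL'\subseteq\cL$ for some $a$. Fix $k>a$ and let $n$ be large. Take constituents $S\supseteq S'\supseteq S''$ for the groups $K_n\supseteq K'_n\supseteq K_{n+a}$. Let $W$ be a vertex of $S''$, hence of $S$. Let $W'$ be a vertex of $S'$ with respect to $\cL'$.

If $w\in W'\cap\cL^*$, then $S'\otimes\chi_{n,k,w}\cong S'$. The group $K_n/K'_n$ is abelian and killed by $p^a$. So Lemma \ref{clifford}(d) shows that $w$ is congruent modulo $p^{k-a}$ to an element of $W_k(S)$. Thus
\[W'[k-a]\subseteq W[k-a],\]
both sides being formed with $\cL$. The same argument for $S'\supseteq S''$ and the lattices $\cL'\supseteq p^a\cL$ gives $\dim W\leq\dim W'$. So the inclusion is an equality. Given $f$, we get $f(W)=f(W')$ if $k$ was chosen large enough. Since $M$ is the sum of such $S'$, the two lattices give the same $\theta(f)$.

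Taking $\cL'=\mathrm{Ad}(g)\cL$ shows that $\theta$ is $G$-equivariant. Its kernel is the ideal of functions vanishing on $Y$, so $Y$ is $G$-stable. By Proposition \ref{vertex}, a $G$-orbit in $Y$ is open and closed. It gives a non-zero $G$-invariant idempotent in $A$, hence a non-zero $G$-stable saturated submodule of $M$. As $M$ is simple, the orbit is all of $Y$.
\end{proof}

From now on we regard $C^\infty(Y)$ as a subalgebra of $A$. Note that $Y$ and $\theta$ depend only on the restriction of $M$ to an arbitrarily small open subgroup.

\subsection{The vertex is parabolic}
Identify $\fg^*$ with $\fg$ by the trace form $\kappa$ of a faithful algebraic representation.

\begin{prop}\label{nilpotent}
Every $W\in Y$ consists of nilpotent elements.
\end{prop}
\begin{proof}
Suppose that $w\in W$ is not nilpotent. Then some homogeneous invariant polynomial of positive degree does not vanish at $w$. By \ref{hyp}(a), a power $f$ of it is the principal symbol of an element $\delta\in U(\fg)_E$ which kills $M^{\an}$. Let $a=\deg f$.

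Choose a basis of $\fg$ with $w(x_1)=1$ and $w(x_i)=0$ for $i>1$. The coefficient of $x_1^a$ in $f$ is $f(w)\neq0$. Divide $x_2,\dots,x_m$ by a large power of $p$, and then rescale the basis, $w$ and $\delta$. In this way we arrange that the $x_i$ span a good lattice $\cL$, that $w$ is the first vector of the dual basis, and that $f$ has integral coefficients and reduces to $x_1^a$. By Proposition \ref{theta}, $W$ is the vertex of a chain $(S_n)$ for this lattice.

Let $n$ be large and put $Z=Z_n(S_n)$. It has the following three properties.

\emph{$Z$ is a non-empty cone.} It is a union of components of $Z_n(M)$, which are cones by Lemma \ref{Zn}. By the same lemma, $Z_n(S_0)\neq\emptyset$. The $K_n$-constituents of $S_0$ are conjugate under $K$, and conjugation preserves the norm of $D_{\rho_0}(K_n)$. So each of them has non-empty $Z_n$.

\emph{$Z$ is stable under translation by $(1,0,\dots,0)$.} Let $\chi=\chi_{n,1,w}$, so that $S_n\otimes\chi\cong S_n$. Write $b'_i=\exp(p^nx_i)-1$. The automorphism $g\mapsto\chi(g)g$ of $D(K_n)$ sends $b'_1$ to $\zeta b'_1+(\zeta-1)$ and fixes the other $b_i'$. It therefore extends to an isometry of $D_{\rho_0}(K_n)$. Its reduction sends $X_1$ to $X_1+1$ and fixes the other $X_i$.

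\emph{$X_1-X_1^p$ vanishes on $Z$.} We have $p^nx_i=\log(1+b'_i)$. In this series only the terms of degrees $1$ and $p$ have norm $\rho_0$, and the others are smaller. Since $(\zeta-1)^{p-1}/p$ reduces to $-1$, the element $p^nx_i/(\zeta-1)$ reduces to $X_i-X_i^p$. For large $n$, the terms of $\delta$ of degree less than $a$ do not contribute to the reduction of $(p^n/(\zeta-1))^a\delta$. This reduction is thus $(X_1-X_1^p)^a$.

By the first two properties, $Z$ contains $0$, hence $(1,0,\dots,0)$, hence the whole first coordinate axis. This contradicts the third.
\end{proof}

Let $P_{\min}$ be our minimal parabolic subgroup, $N_{\min}$ its unipotent radical, and $T\subseteq P_{\min}$ a maximal split torus. Let $\bar N_{\min}$ be the opposite unipotent radical. We use the following standard facts.
\begin{itemize}
\item An algebraic subgroup $H$ with $G/H$ compact contains a conjugate of $TN_{\min}$ \cite[9.3]{BT65}.
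\item $G^+$ is generated by $N_{\min}$ and $\bar N_{\min}$, we have $G=G^+P_{\min}$, and $G/G^+Z(G)$ is compact \cite[\S6]{BT73}.
\item If $Q$ is a standard parabolic subgroup, then every $N_{\min}$-orbit in $G/Q$ other than the base point is infinite, by the Bruhat decomposition.
\end{itemize}

\begin{thm}\label{parabolic}
There is a standard parabolic subgroup $P$, with Lie algebra $\fr p$, such that $Y$ is the orbit of $o=\fr p^\perp$. Thus $Y=G/P$.
\end{thm}
\begin{proof}
By Propositions \ref{vertex} and \ref{theta}, the stabiliser of a point of $Y$ is cocompact. Choose $W\in Y$ whose stabiliser $H$ contains $TN_{\min}$. Put $\fr h=\Lie H$ and $r=\dim W$.

The space $W$ is the sum of its intersections with the weight spaces $\fg_\alpha$ of $T$. As $\fg_0$ contains no non-zero nilpotent element, $W\cap\fg_0=0$. Let $\alpha$ be a positive root and $w\in W\cap\fg_{-\alpha}$. For $v\in\fg_\alpha$ we have $[v,w]\in W\cap\fg_0=0$. Hence $\alpha(s)\kappa(v,w)=\kappa(s,[v,w])=0$ for all $s\in\Lie T$, and so $w=0$. Thus $W\subseteq\Lie N_{\min}\subseteq\fr h$.

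Now $W$ is an ideal of $\fr h$ consisting of nilpotent elements. By Engel's theorem it kills every $\fr h$-composition factor of the faithful representation. So $W\subseteq\fr h^\perp$, and $r\leq\dim G/H$.

On the other hand, $Y$ is a compact analytic submanifold of $\Gr$ of dimension $\dim G/H$. So the number of distinct $W'[n-1]$ with $W'\in Y$ is at least a positive constant times $p^{n\dim G/H}$. By Proposition \ref{vertex}, this number is at most the length of $M$ in $\cQ(K_n)$, which is $O(p^{nr})$ by Corollary \ref{split}. Hence $\dim G/H\leq r$.

It follows that $W=\fr h^\perp$. Then $\fr h\supseteq(\Lie N_{\min})^\perp=\Lie P_{\min}$, so $H$ is a standard parabolic subgroup.
\end{proof}

\subsection{The stalk}
For $y\in Y$, let $A_y$ be the quotient of $A$ by the ideal generated by the functions vanishing at $y$. A smooth $G$-equivariant $C^\infty(G/P)$-module is the smooth induction of its stalk at the base point \cite[2.23]{BZ}. So $A$ is the smooth induction of $A_o$ from $P$ to $G$.

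\begin{prop}\label{stalk}
The ring $A_o$ is semisimple Artinian. The kernel of the action of $P$ on $A_o$ is open in $P$ and contains $N_{\min}$.
\end{prop}
\begin{proof}
Let $r=\dim G/P$, and let $e_n\in A^{K_n}$ be the characteristic function of $K_no$. Then $A_o=\varinjlim e_nA^{K_n}$. For large $n$, the group $P_n=K_n\cap P$ equals $\exp(p^n\cL\cap\fr p)$, and $e_n$ is the sum of the $p^r$ translates of $e_{n+1}$ under $K_n/P_nK_{n+1}$.

Let $S$ be a $K_n$-constituent of $e_nM$. It is the direct sum of $p^r$ translates of $e_{n+1}S$. So $e_{n+1}S$ is simple over $K_{n+1}$, by Corollary \ref{split}. Thus $S\mapsto e_{n+1}S$ maps the classes of $K_n$-constituents of $e_nM$ onto the classes of $K_{n+1}$-constituents of $e_{n+1}M$. These sets are finite, so the map is bijective for all large $n$.

Take such an $n$, and let $\chi$ be a character of $K_n/K_{n+1}$ occurring in $e_nA^{K_{n+1}}$. Then $S'\cong S\otimes\chi$ for two $K_n$-constituents $S,S'$ of $e_nM$. Hence $e_{n+1}S'\cong e_{n+1}S$, and so $S'\cong S$. The vertices of $S$ lie in $K_no$, so $\chi$ comes from $W_1(S)=\fr p^\perp[1]$. It is therefore trivial on $P_n$.

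This shows that $P_n$ acts trivially on $e_nA^{K_{n+1}}$. Consequently the transition map $e_nA^{K_n}\to e_{n+1}A^{K_{n+1}}$ is bijective; its inverse is the sum over $K_n/P_nK_{n+1}$. So $A_o=e_nA^{K_n}$ for large $n$. This ring is semisimple Artinian, and $P_n$ acts trivially on it. Finally, every element of $N_{\min}$ is conjugate under $T$ to an element of $P_n$.
\end{proof}

\begin{cor}\label{length}
For all sufficiently small $U$, the length of $M$ in $\cQ(U)$ is $c\cdot|U\backslash G/P|$, where $c$ is the length of $A_o$. In particular, Theorem \ref{C}(a) holds.
\end{cor}
\begin{proof}
We have $A^U=\prod_{g\in U\backslash G/P}A_o^{\,g^{-1}Ug\cap P}$. The representatives $g$ can be taken in a fixed compact set. So for small $U$, all the groups $g^{-1}Ug\cap P$ act trivially on $A_o$.
\end{proof}

\section{Rigidity}\label{sec-rigid}

The idempotents of $C^\infty(Y)$ need not act on $M$ itself. For the continuous Steinberg representation of $\GL_2(\Qp)$, for example, they act only up to finite dimensional subquotients. We now show that, as soon as $G^+$ acts non-trivially on $B$, those coming from some non-trivial quotient of $Y$ do act.

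\subsection{Two general results}\label{sec-general}
The first is \cite{BI}.

\begin{thm}[Bergman--Isaacs]\label{BI}
Let a finite group act on a $\mathbb Q$-algebra $R$, not necessarily unital. If the only invariant element is $0$, then $R$ is nilpotent.
\end{thm}

Let $Q=LN$ be a proper parabolic subgroup, with opposite $L\bar N$. There are arbitrarily small compact open subgroups $I$ with an Iwahori decomposition $I=\bar N_IL_IN_I$, and elements $z$ in the centre of $L$, with the following property. The groups $z^j\bar N_Iz^{-j}$ and $z^{-j}N_Iz^j$ decrease to $\{1\}$ as $j\to\infty$, and increase to $\bar N$ and $N$ as $j\to-\infty$. For a smooth $C$-representation $\pi$ of $G$, let $h$ be the operator $[IzI]$ on $\pi^I$. Then
\[h^jv=\sum_{u\in\bar N_I/z^j\bar N_Iz^{-j}}uz^jv.\]
The second result is the stabilisation theorem; see \cite[III.3]{Be}, \cite{Bu} or \cite[VI.9.1]{Re}. It applies to our coefficients because $C\cong\mathbb C$ as a field.

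\begin{thm}[Bernstein]\label{stab}
For every smooth representation $\pi$, admissible or not, there is an $h$-stable decomposition $\pi^I=\pi^I_0\oplus\pi^I_*$ such that $h$ is nilpotent on $\pi^I_0$ and bijective on $\pi^I_*$.
\end{thm}

The summands are the kernel and the image of a large power of $h$, so they are functorial in $\pi$.

\subsection{The main dichotomy}

\begin{thm}\label{main}
If $G^+$ acts non-trivially on $B$, then $C^\infty(G/Q)\subseteq B$ for some proper parabolic subgroup $Q\supseteq P$.
\end{thm}
\begin{proof}
For $y\in Y$, let $B(y)$ be the kernel of $B\to A_y$.

\emph{Step 1: a prime ideal.} The $(B,A_o)$-bimodule $A_o$ has finite length. The annihilators in $B$ of its composition factors are prime ideals $\fr a_1,\dots,\fr a_s$. They contain $B(o)$, their product in a suitable order lies in $B(o)$, and $P$ permutes the set of them.

The $G$-stable ideal $\bigcap_{g,i}g\fr a_i$ has its $s$-th power in every $B(y)$. So it is nilpotent, and hence zero by Lemma \ref{ideal}. For $\fr a=\fr a_i$, consider the closed subgroup
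\[\Gamma=\{g\in G:\ g(b)-b\in\fr a\text{ for all }b\in B\}.\]
If $\Gamma$ contained the normal subgroup $G^+$ for every $i$, then $G^+$ would act trivially on $B$. So we may fix $\fr a$ such that $G^+\not\subseteq\Gamma$.

\emph{Step 2: the subgroup $Q$.} Let $Q$ be the normaliser of $\Lie\Gamma$ in $G$. It contains $\Gamma$. The stabiliser of $\fr a$ in $P$ normalises $\Gamma$. It has finite index in $P$, so it is Zariski dense in $P$. Hence $Q\supseteq P$, and $Q$ is parabolic.

By Proposition \ref{stalk}, $N_{\min}\subseteq\Gamma$. If $Q=G$, then $\Lie\Gamma$ also contains $\Lie\bar N_{\min}$, so $\Gamma$ contains an open subgroup of $\bar N_{\min}$. Since a subgroup of finite index in $T$ normalises $\Gamma$, we get $\bar N_{\min}\subseteq\Gamma$, and so $G^+\subseteq\Gamma$. Therefore $Q\neq G$.

Suppose that $y=go$ and $B(y)\subseteq\fr a$. The group $gN_{\min}g^{-1}$ acts trivially on $A_y$, so it lies in $\Gamma\subseteq Q$. Then $N_{\min}$ fixes the point $g^{-1}Q$, and $g\in Q$. We have shown that
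\begin{equation}\label{separate}
B(y)\not\subseteq\fr a\qquad\text{for all }y\notin Q/P.
\end{equation}

\emph{Step 3: an invariant operator with small support.} Choose $I$ and $z$ for $Q=LN$ as in \S\ref{sec-general}. Put $\Omega=IQ/Q=\bar N_IQ/Q$. For a compact open $\Omega'\subseteq G/Q$, write $e_{\Omega'}\in A$ for its characteristic function. Let $J=B\cap e_\Omega A$, an $I$-stable ideal of $B$.

For each $y\in Y$ not lying over $\Omega$, choose $b_y\in B(y)\setminus\fr a$ by \eqref{separate}. It vanishes in the stalks near $y$. By compactness, a finite product of the ideals $Bb_yB$ lies in $J$. Since $\fr a$ is prime, $J\not\subseteq\fr a$.

We claim that $J^I\neq0$. Otherwise $J^U$ is nilpotent for every open normal subgroup $U$ of $I$, by Theorem \ref{BI}. Let $c$ be the length of $A_o$ as a right module. Then $(J^U)^cA_o=0$ for all $U$. So $J^c\subseteq B(o)\subseteq\fr a$, which is impossible. Fix $0\neq b\in J^I$.

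\emph{Step 4: cutting $b$ into pieces.} Let $A_Q$ be the stalk of the $C^\infty(G/Q)$-module $A$ at the base point. It is the smooth induction of $A_o$ from $P$ to $Q$. The group $N$ is normal in $Q$ and contained in $N_{\min}$, so it acts trivially on $A_Q$. Passing to the stalk thus gives an isomorphism
\[e_\Omega A^I\cong A_Q^{\,L_IN_I}=A_Q^{\,L_I}.\]
For each $j\geq0$, the sets $uz^j\Omega$ with $u\in\bar N_I/z^j\bar N_Iz^{-j}$ partition $\Omega$. Hence $h$ preserves $e_\Omega A^I$, and corresponds to the action of $z$ on $A_Q^{\,L_I}$. So $h$ is bijective on $e_\Omega A^I$, and $e_\Omega A^I\subseteq A^I_*$.

Now apply Theorem \ref{stab} to $B\subseteq A$. It gives $b\in B^I\cap A^I_*=B^I_*$. So $b=h^jb_j$ with $b_j\in B^I_*$. Since $h$ is injective on $A^I_*$ and bijective on $e_\Omega A^I$, we have $b_j\in e_\Omega A^I$. Therefore
\[e_{uz^j\Omega}\,b=(uz^j)(b_j)\in B.\]
The functions $e_{uz^j\Omega}$ span $C^\infty(\Omega)$. So $b$ lies in the $G$-stable ideal
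\[\fr c=\{b'\in B:\ C^\infty(G/Q)\,b'\subseteq B\}.\]

\emph{Step 5: conclusion.} Let $e\in C^\infty(G/Q)$ be an idempotent, fixed by a compact open subgroup $U$. Let $M(e)$ be the saturated $U$-submodule corresponding to the image of $e$. Then $M(e)\cap M(1-e)$ is negligible, hence zero. For $b'\in\fr c$, the operator $eb'\in B$ maps $M$ into $M(e)$, because its image in $M/M(e)$ is negligible. The same holds for $1-e$. So
\[b'M\subseteq M(e)\oplus M(1-e)\qquad\text{for all }b'\in\fr c.\]
By Lemma \ref{ideal}, $M=M(e)\oplus M(1-e)$. This says that $e\in B$.
\end{proof}

We use Schur's lemma of Dospinescu and Schraen \cite[Theorem 1.1]{DS}: an absolutely irreducible admissible Banach or locally analytic representation of a $p$-adic Lie group has only scalar endomorphisms.

\begin{prop}\label{finite}
If $G^+$ acts trivially on $B$, then $M$ is rigid and $B$ is finite dimensional.
\end{prop}
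\begin{proof}
Since $G^+$ is transitive on $Y$, the map $B\to A_o$ is injective. By Proposition \ref{stalk}, the kernel $G_1$ of the action on $B$ contains an open subgroup of $P$. It also contains $\bar N_{\min}$, so it is open in $G$. By Schur's lemma it contains $Z(G)$. As $G/G^+Z(G)$ is compact, $G_1$ has finite index. So $M$ is rigid, and
\[B=\End_{G_1}(M)=\Hom_G(M,M\otimes C[G/G_1]).\]
By Schur's lemma, $j$ linearly independent elements of this space embed $M^{\oplus j}$ in $M\otimes C[G/G_1]$. Comparing lengths in $\cQ(U)$ for $U\subseteq G_1$ gives $j\leq[G:G_1]$.
\end{proof}

\subsection{Modules of finite length}

\begin{prop}\label{finlength}
Suppose that $M$ is rigid and has finite length for one compact open subgroup. Then, for every compact open $U$, every $U$-submodule of $M$ is $G_1$-stable.
\end{prop}
\begin{proof}
For the given subgroup, $M$ has a smallest submodule with negligible quotient. By the first sentence of the proof of Lemma \ref{clifford}, the same submodule has this property for every compact open subgroup. So it is $G$-stable, and equal to $M$. Thus $M$ has no non-zero negligible quotient, and $A=B$.

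By Lemma \ref{clifford}(b), the saturation of a $U$-submodule $M'$ is $eM$ for an idempotent $e\in B^U$. Then $eM/M'$ is a negligible quotient of $M$, so $M'=eM$. Finally, $e$ commutes with $G_1$.
\end{proof}

\section{Banach representations}

\subsection{Imprimitivity}\label{sec-imprim}
We realise $\Ind_Q^G\sigma$ as the space of continuous functions $f:G\to\sigma$ with $f(gq)=q^{-1}f(g)$.

Let $\Omega=\bar N_IQ/Q$ as above. Every compact open subset of $\Omega$ is a finite disjoint union of sets $uz^j\Omega$. Hence every compact open subset of $G/Q$ is a finite disjoint union of $G$-translates of $\Omega$. In particular, if $C^\infty(G/Q)\subseteq B$, then all its idempotents are defined over one finite extension $E$.

\begin{prop}\label{imprim}
Let $\Pi$ be an admissible unitary Banach representation of $G$, and $Q=LN$ a proper parabolic subgroup. Suppose that the algebra $C^\infty(G/Q,E)$ acts on $\Pi$ by continuous operators, compatibly with $G$. Then $\Pi\cong\Ind_Q^G\sigma$, compatibly with this action, for an admissible unitary representation $\sigma$ of $L$.
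\end{prop}
\begin{proof}
Fix an invariant norm. By the remark above and the ultrametric inequality, every $e_{\Omega'}$ has operator norm at most that of $e_\Omega$. Replace the norm by the equivalent invariant norm $\sup_{\Omega'}\|e_{\Omega'}v\|$. Then $\|v\|=\max_i\|e_{\Omega_i}v\|$ for every finite partition of $G/Q$ into compact open sets $\Omega_i$.

For $y\in G/Q$, let $\Pi_y$ be the quotient of $\Pi$ by the closure of the sum of the $e_{\Omega'}\Pi$ with $y\notin\Omega'$. Its quotient norm is $\|v\|_y=\inf_{\Omega'\ni y}\|e_{\Omega'}v\|$. By compactness, $\|v\|=\sup_y\|v\|_y$.

Let $\sigma$ be the fibre at the base point, a unitary representation of $Q$. The map
\[\Pi\to\Ind_Q^G\sigma,\qquad v\mapsto\big(g\mapsto[g^{-1}v]\big),\]
is then an isometry. Its image is stable under $C^\infty(G/Q,E)$ and maps onto every fibre. So the image is dense, and the map is an isomorphism.

Let $\tau=\sigma^\circ/p^i\sigma^\circ$, where $\circ$ denotes the unit ball. For compact open $U$, the group $\tau^{U\cap Q}$ embeds in the finite group $(\Pi^\circ/p^i\Pi^\circ)^U$. So $\sigma$ is an admissible representation of $Q$. For $j\geq0$ we have
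\[z^j\tau^{L_IN_I}=\tau^{L_Iz^jN_Iz^{-j}}\subseteq\tau^{L_IN_I},\]
and equality holds by finiteness. So $N$ fixes $\tau^{L_IN_I}$. As $I$ is arbitrarily small and $i$ is arbitrary, $N$ acts trivially on $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{C}(b)]
The dual $M$ of $\Pi$ satisfies Hypothesis \ref{hyp}. If $G^+$ acts trivially on $B$, then $\Pi$ is rigid by Proposition \ref{finite}. Otherwise $\Pi$ is induced, by Theorem \ref{main} and Proposition \ref{imprim}. An induced representation is not rigid, because $G^+$ acts non-trivially on the multiplication operators $C^\infty(G/Q)$. This proves Theorem \ref{A}. Theorem \ref{C}(b) now follows from Proposition \ref{finlength}.
\end{proof}

\subsection{Restriction and induction}\label{sec-resind}
Let $\Pi$ be as in Theorem \ref{A}, with dual $M$.

\begin{lem}\label{central}
Suppose that $\Pi=\Ind_{Q_1}^G\sigma_1$ with $Q_1$ standard. Then $P\subseteq Q_1$, and the multiplication action of $C^\infty(G/Q_1)$ is the one given by $\theta$.
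\end{lem}
\begin{proof}
Multiplication gives a $P$-equivariant homomorphism $C^\infty(G/Q_1)\to A_o$. Since $A_o$ is Artinian, it factors through the functions on a finite $P$-stable subset of $G/Q_1$. This subset is $N_{\min}$-stable, so it is the base point. Hence $P\subseteq Q_1$, and the two actions agree in the stalk at $o$. By $G$-equivariance they agree in all stalks.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The $G$-stable unital subalgebra $B\cap C^\infty(Y)$ corresponds to a $G$-equivariant quotient of $G/P$. So it equals $C^\infty(G/Q)$ for a parabolic subgroup $Q=LN$ containing $P$. By Proposition \ref{imprim}, $\Pi=\Ind_Q^G\sigma$, where $\sigma=\Pi$ if $Q=G$. The representation $\sigma$ is absolutely irreducible, because $\Pi$ is. It is not induced, by transitivity of induction and Lemma \ref{central}.

Evaluation at $1$ maps $\Pi^{\an}$ onto $\sigma^{\an}$: a vector $v\in\sigma^{\an}$ is the value of the function supported on $\bar N_IQ$ and given by $uq\mapsto q^{-1}v$. This map factors through the $\Lie N$-coinvariants. On these, $Z(\fg)$ acts through the Harish-Chandra homomorphism $Z(\fg)\to Z(\Lie L)$, which is finite. So $\sigma$ is $Z(\Lie L)$-finite, and it is rigid by Theorem \ref{A}.

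Suppose also that $\Pi=\Ind_{Q_1}^G\sigma_1$ with $Q_1$ standard and $\sigma_1$ rigid. By Lemma \ref{central}, $Q\subseteq Q_1$, and $\sigma_1$ is the fibre $\Ind_Q^{Q_1}\sigma$ of $\Pi$ at the base point of $G/Q_1$. Rigidity forces $Q_1=Q$, and then $\sigma_1\cong\sigma$.

(a) We have the Mackey decomposition
\begin{equation}\label{mackey}
\Pi|_U=\bigoplus_{g\in U\backslash G/Q}\Ind_{U\cap gQg^{-1}}^U\,{}^g\sigma.
\end{equation}
Since $C^\infty(G/Q)$ is central in $B$, a $U$-endomorphism acts on every fibre. It is determined by its action on one fibre in each $U$-orbit, where it commutes with the stabiliser. Conversely, any such endomorphisms of the fibres induce an endomorphism of \eqref{mackey}. This gives the formula. Each factor is finite dimensional by Proposition \ref{finite} for $\sigma$.

(b) An isomorphism $\Pi|_U\cong\Pi'|_U$ respects $Y$, $\theta$ and $B$. So $Q=Q'$, and the isomorphism is $C^\infty(G/Q)$-linear. On the fibres at the base point it gives an isomorphism $\phi:\sigma\to\sigma'$ which commutes with an open subgroup of $L$. The space of all maps $\sigma\to\sigma'$ commuting with some open subgroup is a smooth representation of $L$. It is finite dimensional, by composition with $\phi^{-1}$ and Proposition \ref{finite}. So its kernel is an open normal subgroup of $L$, and this subgroup commutes with $\phi$.

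The converse follows from \eqref{mackey}, taking the representatives $g$ in a fixed compact set and $U$ small enough.
\end{proof}

\begin{cor}\label{GLn}
Let $G=\GL_n(F)$, let $\Pi,\Pi'$ be as in Theorem \ref{A} with $\Pi$ not induced, and let $U$ be any open subgroup. Then $\Pi|_U\cong\Pi'|_U$ over some finite extension of $E$ if and only if $\Pi'\cong\Pi\otimes(\eta\circ\det)$ over some finite extension, for a character $\eta$ of $F^\times/\det U$.
\end{cor}
\begin{proof}
One direction is clear. Suppose that $\Pi|_U\cong\Pi'|_U$. By the proof of (b), the space $\Hom_U(\Pi,\Pi')$ is finite dimensional, and its elements commute with $G^+=\SL_n(F)$. So the abelian group $G/UG^+=F^\times/\det U$ acts on it. A common eigenvector is a non-zero $G$-map from a twist of $\Pi$ to $\Pi'$, hence an isomorphism.
\end{proof}

\section{Locally analytic representations}\label{sec-la}

In this section $G$ is semisimple, and $V$ is a tame absolutely irreducible admissible locally analytic representation. By Schur's lemma $V$ has an infinitesimal character. So its dual $M$ satisfies Hypothesis \ref{hyp}.

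\subsection{Geometric induction}
For a closed subgroup $H$ of $G$, let $\widehat U(\fg,H)$ be Ardakov's algebra \cite[\S6.2]{Ar21}, \cite[\S3.6]{AS}. If $H\subseteq K$, it has a Fr\'echet--Stein presentation
\[\widehat U(\fg,H)=\varprojlim R_n(H),\qquad R_n(H)=U_n\rtimes_{K_n}HK_n,\]
for suitable Banach completions $U_n$ of $U(\fg)_E$. If $H$ is also open, this algebra is $D(H)$ \cite[6.5.1]{Ar21}. We write $\widehat\otimes$ for base change of coadmissible modules.

\begin{defn}\label{geomind}
$V$ is \emph{geometrically induced} from $Q$ if, after enlarging $E$, there is a coadmissible $\widehat U(\fg,Q)$-submodule $M_Q\subseteq M$ such that, for every good lattice,
\[M=\bigoplus_{s\in K\backslash G/Q}D(K)\,\widehat\otimes_{\widehat U(\fg,K\cap sQs^{-1})}\,sM_Q.\]
\end{defn}

This is the version for modules of the formula that defines geometric induction of equivariant $\mathcal D$-modules; compare \cite[\S\S3.2 and 6.2]{AS}.

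\begin{prop}\label{laimprim}
If $C^\infty(G/Q)\subseteq B$, then $V$ is geometrically induced from $Q$.
\end{prop}
\begin{proof}
Let $H=K\cap Q$, and let $e_j$ be the characteristic function of $K_jQ/Q$. Its stabiliser in $K$ is $HK_j$, and
\[e_jM=D(HK_j)\otimes_{D(HK_n)}e_nM\qquad\text{for }n\geq j.\]
Put $M_{Q,n}=R_n(H)\otimes_{D(HK_n)}e_nM$, a finitely generated $R_n(H)$-module. The displayed formula gives $R_n(H)\otimes_{R_{n+1}(H)}M_{Q,n+1}=M_{Q,n}$. So $M_Q=\varprojlim M_{Q,n}$ is a coadmissible $\widehat U(\fg,H)$-module. The formula also gives
\[e_jM=\varprojlim_nR_n(HK_j)\otimes_{R_n(H)}M_{Q,n}=\varprojlim_n\bigoplus_{g\in HK_j/HK_n}gM_{Q,n}.\]
For $j=0$ this says that $e_0M=D(K)\,\widehat\otimes_{\widehat U(\fg,H)}M_Q$. Intersecting over $j$, we see that $M_Q=\bigcap_je_jM$ is the space of vectors supported at the base point. So $M_Q$ is $Q$-stable and independent of $K$. The same argument applies at each point $sQ$, where the space of supported vectors is $sM_Q$. Now sum over the $K$-orbits in $G/Q$.
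\end{proof}

\subsection{Irreducibility under the Lie algebra}

\begin{proof}[Proof of Theorem \ref{D}]
By Theorem \ref{main} and Proposition \ref{laimprim}, $G^+$ acts trivially on $B$. So $V$ is rigid, by Proposition \ref{finite}.

Recall that $M=\varprojlim M_\rho$, and that $M$ has dense image in each Banach space $M_\rho$. For fixed $\rho$ and large $n$, the exponential series converges in $D_\rho(K)$ on $p^n\cL$. So $K_n$ lies in the closure of $U(\fg)_E$ in $D_\rho(K)$.

(a) Choose $\rho$ such that $\dim\Ch(S_\rho)=d$ for each of the finitely many classes of $K$-constituents $S$. The kernel $M'$ of $M\to M_\rho$ satisfies $M'_\rho=0$, by exactness. So $M'$ is negligible, hence zero.

Let $f:M\to M$ be continuous and $\fg$-linear. The composite $M\xrightarrow{f}M\to M_\rho$ extends to a bounded $\fg$-linear map $M_{\rho'}\to M_\rho$ for some $\rho'\geq\rho$. This map commutes with $K_n$ for large $n$. Since $M\to M_\rho$ is injective, so does $f$. By rigidity, $f$ commutes with $G_1$.

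(b) Here $G_1=G$, so $M$ is simple over every $K_n$, by Proposition \ref{finlength}. Let $M'\neq0$ be a closed $\fg$-stable subspace of $M$, and fix any $\rho$. The closure of the image of $M'$ in $M_\rho$ is stable under $K_n$ for large $n$. Its preimage in $M$ is a non-zero closed $K_n$-stable subspace, so it is $M$. Thus $M'$ has dense image in every $M_\rho$, and $M'=M$. The statement for $V$ follows by duality.
\end{proof}

\end{document}
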